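# Dade's Invariant Conjecture reduces to a congruence modulo $p$

Claude

*Autonomous unpublished manuscript*

**Abstract:** The reductions of the counting conjectures to simple groups ask for bijections compatible with automorphisms, a requirement which looks much stronger than any numerical statement. We show that, for $p\ge 5$, the equivariance in Dade's Conjecture follows from a numerical statement. If Uno's refinement of Dade's Ordinary Conjecture holds for all finite groups, then Dade's Invariant Conjecture holds for all finite groups and all groups of automorphisms. Moreover, Uno's refinement is equivalent to a congruence modulo $p$ on sums of squares. The proof rests on an unconditional nonvanishing theorem for characters of defect zero, whose analytic part is given in an Appendix.

## 1. Introduction

**1.1.** In [13], Lluis Puig proposes a reduction of Robinson's equivariant form of Alperin's Conjecture [14] to the same statement on central extensions of almost-simple groups. He asks how much equivariance such a reduction really needs. Robinson's condition only involves *cyclic* groups of automorphisms, since it compares two permutation characters. By contrast, Dade's Invariant Conjecture [2] and the inductive conditions of Navarro and Tiep [11] and of Späth [15] ask for isomorphisms of *sets* with operators. They therefore involve the fixed points of *every* group of automorphisms.

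**1.2.** A proof of the numerical form of Alperin's Conjecture, obtained by counting covers of curves of genus one, has recently appeared in the preprint [12]. It provides no bijections, so it is natural to ask whether equivariance can be recovered from numerical statements alone. We show that this is possible in Dade's Conjecture for $p\ge5$, once the degree congruences of Isaacs and Navarro [6] are taken into account. These congruences do not mention automorphisms, but they force equivariance under all of them.

**1.3.** Let $p$ be a prime and $k$ an algebraic closure of $\mathbb F_p$. We fix embeddings of $\bar{\mathbb Q}$ in $\mathbb C$ and in $\bar{\mathbb Q}_p$. All groups are finite. For a central idempotent $e$ of $kH$, denote by ${\rm Irr}(H,e)$ the set of ordinary irreducible characters of $H$ in the blocks occurring in $e$. For $\theta\in{\rm Irr}(H)$ write
$$|H|/\theta(1)=p^{d(\theta)}\,r(\theta),\qquad p\nmid r(\theta). \tag{1.3.1}$$
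The integers $d(\theta)$ and $r(\theta)$ are the *defect* and the *residue* of $\theta$.

**1.4.** A *chain* of a group $G$ is a sequence $\sigma=(1=P_0<P_1<\dots<P_\ell)$ of elementary abelian $p$-subgroups. We set $|\sigma|=\ell$ and denote by $G_\sigma$ the stabilizer of $\sigma$. For a central idempotent $e$ of $kG$ we set $e_\sigma={\rm Br}_{P_\ell}(e)$. Since $P_\ell C_G(P_\ell)\le G_\sigma\le N_G(P_\ell)$, this is the sum of the blocks of $G_\sigma$ which induce blocks occurring in $e$ [10, Theorem 4.14]. In particular, for a given $e$, *the idempotent $e_\sigma$ only depends on the subgroup $G_\sigma$.*

Let $X(G,e)$ be the set of $G$-orbits of pairs $(\sigma,\theta)$ with $\theta\in{\rm Irr}(G_\sigma,e_\sigma)$. If $x$ is the orbit of $(\sigma,\theta)$, we set
$$\varepsilon(x)=(-1)^{|\sigma|},\qquad d(x)=d(\theta),\qquad r(x)=r(\theta). \tag{1.4.1}$$
Denote by $X^d(G,e)$ the set of elements of defect $d$, and by $X^d_+(G,e)$ and $X^d_-(G,e)$ its subsets where $\varepsilon$ equals $1$ and $-1$. The stabilizer ${\rm Aut}(G)_e$ acts on all these sets.

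**1.5.** Consider the following three statements. Each of them is understood *for every group $G$, every block $b$ of $kG$ and every $d\ge1$.*

(C) *We have*
$$\sum_{x\in X^d(G,b)}\varepsilon(x)\,r(x)^2\equiv0\pmod p. \tag{1.5.1}$$

(U) *For any integer $r$ prime to $p$, the sets $X^d_+(G,b)$ and $X^d_-(G,b)$ have the same number of elements $x$ such that $r(x)\equiv\pm r\pmod p$.*

(I) *There is an ${\rm Aut}(G)_b$-equivariant bijection between $X^d_+(G,b)$ and $X^d_-(G,b)$.*

Statement (U) is Uno's refinement [16] of Dade's Ordinary Conjecture [1], and (I) is Dade's Invariant Conjecture [2]. They are often written with radical chains, which give the same alternating sums [8, Proposition 3.3], [1, §3]. They are also usually restricted to blocks of positive defect in groups with $O_p(G)=1$. This makes no difference: $X^d(G,b)$ is empty if $b$ has defect zero, and the chains cancel in pairs if $O_p(G)\neq1$ (see 2.2). Our first main result is the following.

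**Theorem 1.6.** *Assume that $p\ge5$. Then* (C) *and* (U) *are equivalent, and they imply* (I).

**1.7.** We do not prove (C) itself. The theorem is an implication between conjectures, and the proof of (I) for one group uses (C) for much larger groups. We do not claim that the bijections in (I) preserve residues or Clifford theory, so the Character Triple Conjecture of [15] is not reached. For $p=2$ and $p=3$ the residues carry no information and the method does not apply.

Our second main result, Theorem 2.10, is unconditional. The Classification of the Finite Simple Groups enters only in its proof, through the list of transitive groups of prime degree.

We use three classical tools: the cancellation of chains of Knörr and Robinson [8], Hall's Möbius inversion [5] and tensor induction. The link between the zeros of a modular form and the growth of the coefficients of its logarithmic derivative is also known; see for instance [9]. The Appendix gives the form of this link which we need at prime indices.

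## 2. The obstruction

**2.1.** Let $\eta$ be an *even* Dirichlet character modulo $p$, and $T$ an indeterminate. Define a completely multiplicative function $\nu$ on the positive integers by $\nu(p^dr)=\eta(r)T^d$ for $p\nmid r$. For $\theta\in{\rm Irr}(H)$ write $\nu(\theta)=\nu(|H|/\theta(1))$, and define $\nu(x)$ similarly for $x\in X(G,e)$. Set
$$F(H,e)=\sum_{\theta\in{\rm Irr}(H,e)}\nu(\theta), \tag{2.1.1}$$
$$D(G,e)=\sum_{x\in X(G,e)}\varepsilon(x)\nu(x)=\frac1{|G|}\sum_\sigma(-1)^{|\sigma|}\,|G_\sigma|\,F(G_\sigma,e_\sigma), \tag{2.1.2}$$
where $\sigma$ runs over all the chains of $G$. We add the index $\eta$ when necessary. By Fourier inversion on $\mathbb F_p^*/\{\pm1\}$, statement (U) holds if and only if the following statement holds for every even $\eta$.

(U$_\eta$) *For every group $G$ and every central idempotent $e$ of $kG$, the polynomial $D_\eta(G,e)$ is constant.*

**2.2.** Suppose that a $G$-stable set of chains carries an involution which commutes with $G$ and changes the length by one. Paired chains have the same stabilizer. Hence, by 1.4, this set contributes nothing to 2.1.2.

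For instance, let $Z\ne1$ be a normal elementary abelian $p$-subgroup of $G$. Given $\sigma$, set $C=C_Z(P_\ell)\neq1$ and let $i$ be maximal such that $C\not\le P_i$. Delete $P_iC$ from $\sigma$ if it is a term of $\sigma$, and insert it otherwise. This does not change $C$, so we get an involution on the set of all chains.

**2.3.** Let $W$ be a group, $\alpha\in H^2(W,\mathbb C^*)$ and $U\le W$. Set
$$F_\alpha(U)=\sum_\psi\nu\big(|U|/\psi(1)\big), \tag{2.3.1}$$
where $\psi$ runs over the irreducible characters of the group algebra of $U$ twisted by $\alpha$. Denoting by $\mu$ the Möbius function of the lattice of subgroups, set
$$M_\alpha(W)=\sum_{U\le W}\mu(U,W)\,|U|\,F_\alpha(U). \tag{2.3.2}$$
We omit $\alpha$ when it is trivial.

If $V$ is a *proper* subgroup of $W$ and $g$ is any function on the subgroups of $V$, then
$$\sum_{U\le W}\mu(U,W)\,g(U\cap V)=0. \tag{2.3.3}$$
Indeed, we can write $g(L)=\sum_{H\le L}h(H)$ for a suitable function $h$. The coefficient of $h(H)$ in 2.3.3 is then $\sum_{U\ge H}\mu(U,W)$, which vanishes since $H\ne W$.

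**2.4.** Let $W$ act on $G$ and fix a central idempotent $e$ of $kG$. Set $A=G\rtimes W$, and $A_U=G\rtimes U$ for $U\le W$.

Let $\mathcal P$ be an $A$-stable set of elementary abelian $p$-subgroups of $G$ containing $1$. Assume that every elementary abelian $p$-subgroup $P$ of $G$ lies in a smallest member $\bar P$ of $\mathcal P$. A *$\mathcal P$-chain* is a chain with all its terms in $\mathcal P$. Denote by $X_{\mathcal P}$ the corresponding subset of $X(G,e)$.

The chains of $G$ which are not $\mathcal P$-chains contribute nothing to $D(A_U,e)$. Indeed, take the last term $P_i\notin\mathcal P$, insert or delete $\bar P_i$, and apply 2.2.

Let $x\in X_{\mathcal P}$ be the orbit of $(\sigma,\theta)$. Its stabilizer $W_x$ is naturally isomorphic to $A_{\sigma,\theta}/G_\sigma$, so Clifford theory provides a class $\alpha_x\in H^2(W_x,\mathbb C^*)$. Set $B=(A_U)_\sigma$. The irreducible characters $\chi$ of $B$ over $\theta$ correspond to the irreducible $\alpha_x$-twisted characters $\psi$ of $U\cap W_x$, in such a way that
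$$\frac{|B|}{\chi(1)}=\frac{|G_\sigma|}{\theta(1)}\cdot\frac{|U\cap W_x|}{\psi(1)}. \tag{2.4.1}$$
The $B$-orbit of $\theta$ has $|B|/(|G_\sigma||U\cap W_x|)$ elements. Consequently
$$|B|\,F(B,e_\sigma)=|G_\sigma|\sum_{\theta\in{\rm Irr}(G_\sigma,e_\sigma)}\nu(\theta)\,|U\cap W_x|\,F_{\alpha_x}(U\cap W_x), \tag{2.4.2}$$
where $x$ varies with $\theta$. Summing over the $\mathcal P$-chains, we get
$$|U|\,D(A_U,e)=\sum_{x\in X_{\mathcal P}}\varepsilon(x)\nu(x)\,|U\cap W_x|\,F_{\alpha_x}(U\cap W_x)+E(U). \tag{2.4.3}$$
Here
$$E(U)=\frac1{|G|}\sum_\sigma(-1)^{|\sigma|}\,|(A_U)_\sigma|\,F\big((A_U)_\sigma,e_\sigma\big), \tag{2.4.4}$$
where $\sigma$ runs over the chains of $A_U$ which are not contained in $G$.

**Proposition 2.5.** *With the notation above, if $O_p(W)=1$ then*
$$\sum_{U\le W}\mu(U,W)\,|U|\,D(A_U,e)=\sum_{x\in(X_{\mathcal P})^W}\varepsilon(x)\nu(x)\,M_{\alpha_x}(W). \tag{2.5.1}$$

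**Proof:** Multiply 2.4.3 by $\mu(U,W)$ and sum over $U$. By 2.3.3, the elements $x$ with $W_x\neq W$ contribute nothing. The other elements give the right-hand member.

It remains to deal with $E(U)$. Let $\sigma$ be a chain of $A$ not contained in $G$. Denote by $R\neq1$ the image in $W$ of its last term, and by $V$ the image of $A_\sigma$. Then $R$ is a normal $p$-subgroup of $V$, so $V\ne W$.

The chain $\sigma$ lies in $A_U$ if and only if $R\le U\cap V$. In that case $(A_U)_\sigma$ is the inverse image of $U\cap V$ in $A_\sigma$, while the element $e_\sigma$ of $kG$ does not depend on $U$. Thus the contribution of $\sigma$ to $E(U)$ is a function of $U\cap V$, and 2.3.3 applies again. ∎

**2.6.** We now enlarge the group of operators. Let a group $Q$ act on $G$ and fix $e$, and let $W$ be *any* group containing $Q$. Set $n=|W:Q|$, choose representatives $t_1=1,t_2,\dots,t_n$ for the left cosets, and write
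$$wt_i=t_{w(i)}\,q(w,i),\qquad w\in W,\quad q(w,i)\in Q. \tag{2.6.1}$$
Then $W$ acts on $G^n$ by
$$(w\cdot g)_{w(i)}=q(w,i)\cdot g_i, \tag{2.6.2}$$
and it fixes $e^{\otimes n}$.

We apply 2.4 to $(G^n,e^{\otimes n})$, taking for $\mathcal P$ the set of direct products of $n$ elementary abelian $p$-subgroups of $G$. Here $\bar P$ is the product of the $n$ projections of $P$.

**Lemma 2.7.** *There is a bijection $y\mapsto x$ from $X(G,e)^Q$ onto $(X_{\mathcal P})^W$ such that*
$$\varepsilon(x)=\varepsilon(y),\qquad\nu(x)=\nu(y)^n,\qquad\alpha_x={\rm cor}_Q^W(\alpha_y). \tag{2.7.1}$$

**Proof:** A *weak chain* is defined like a chain, but allowing repeated terms. A $\mathcal P$-chain of length $\ell$ is a family of $n$ weak chains of $G$ of length $\ell$ such that, at each step, at least one of them increases. Its stabilizer and its idempotent are the products of those of the weak chains.

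Hence an element of $X_{\mathcal P}$ is a family $(y_1,\dots,y_n)$ of $G$-orbits of pairs, each formed by a weak chain and a character. The group $W$ acts on these families by formula 2.6.2.

We have $q(t_i,1)=1$ for all $i$, and $q(u,1)=u$ for $u\in Q$. It follows that a family is fixed by $W$ if and only if it has the form $(y,\dots,y)$ with $y$ fixed by $Q$. In such a family all the weak chains increase at the same steps, so they are chains. This gives the bijection and the first two equalities.

Let $(\tau,\theta)$ represent $y$, and set $B=(G\rtimes Q)_\tau$. Since $Q$ fixes $y$, the group $B$ fixes $\theta$ and $B/G_\tau\cong Q$. Choose a projective representation $\pi$ of $B$ associated with $\theta$, on a space $S$, whose factor set $\beta$ is inflated from $Q$.

To an element $gw$ of $G^n\rtimes W$ attach the elements $a_i=g_{w(i)}q(w,i)$ of $G\rtimes Q$. Then $gw$ stabilizes $(\tau,\dots,\tau)$ if and only if all the $a_i$ belong to $B$. Moreover, the elements attached to a product $(gw)(g'w')$ are the $a_{w'(i)}a'_i$.

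Let an element $gw$ of this stabilizer act on $S^{\otimes n}$ by applying $\pi(a_i)$ to the $i$-th factor and moving that factor to the place $w(i)$. This is a projective representation associated with $\theta^{\otimes n}$. Its factor set is
$$(w,w')\longmapsto\prod_{i=1}^n\beta\big(q(w,w'(i)),\,q(w',i)\big), \tag{2.7.2}$$
which is the usual formula for the corestriction of $\beta$. ∎

**Corollary 2.8.** *Assume* (U$_\eta$). *With the notation of 2.6, suppose that $O_p(W)=1$, that ${\rm cor}_Q^W$ is trivial on $H^2(Q,\mathbb C^*)$, and that $M(W)\ne0$. Then the polynomial*
$$\sum_{y\in X(G,e)^Q}\varepsilon(y)\,\nu(y)^n \tag{2.8.1}$$
*is constant.*

**Proof:** By Proposition 2.5 and Lemma 2.7, its product with $M(W)$ is a linear combination, with integer coefficients, of the constants $D(G^n\rtimes U,e^{\otimes n})$. Since $M(W)$ is a nonzero polynomial, the assertion follows. ∎

**2.9.** Thus the possible vanishing of $M(W)$ is what obstructs the passage from numerical to equivariant statements. Denote by $F^0(U)$ and $M^0(W)$ the constant terms of $F(U)$ and $M(W)$. Then $F^0(U)$ is the sum of $\eta(r(\theta))$ over the characters $\theta$ of $U$ of defect zero, and
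$$|U|\,F^0(U)=\sum_{H\le U}M^0(H). \tag{2.9.1}$$

For $\eta=1$ the obstruction is real. By the Knörr–Robinson form of Alperin's Conjecture [8], [12], the integer $|U|F^0(U)$ is then the signed number of triples $(\sigma,a,b)$, where $\sigma$ is a chain of $U$ and $a,b$ are commuting elements of $U_\sigma$. Hence $M^0(W)$ is the signed number of such triples which generate $W$. In particular, it vanishes whenever $W$ is not solvable. This remark is not used in the proofs.

For $\eta\ne1$ the situation changes. For example, take $p=5$, $\eta$ the Legendre symbol and $W=\mathfrak A_5$. The subgroups with $\mu(U,W)\ne0$ give the following table.

| $U$ | $\mathfrak A_5$ | $\mathfrak A_4$ | $D_{10}$ | $\mathfrak S_3$ | $C_3$ | $C_2$ | $1$ |
|---|---|---|---|---|---|---|---|
| sum of $\mu$ over the conjugates | $1$ | $-5$ | $-6$ | $-10$ | $20$ | $60$ | $-60$ |
| $\lvert U\rvert F^0(U)$ | $-60$ | $-24$ | $0$ | $6$ | $-9$ | $-4$ | $1$ |

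Thus $M^0(\mathfrak A_5)=-480$. Our second main result provides such groups $W$ containing any given group.

**Theorem 2.10.** *Assume that $p\ge5$, and let $\eta$ be a nontrivial even Dirichlet character modulo $p$. Then there are infinitely many primes $m$ such that*
$$M^0(\mathfrak A_m)+M^0(\mathfrak S_m)\ne0. \tag{2.10.1}$$

## 3. Proof of the second main result

**3.1.** Consider the series
$$f(t)=\sum_{n\ge0}F^0(\mathfrak S_n)\,t^n,\qquad \frac{tf'(t)}{f(t)}=\sum_{n\ge1}\gamma_n\,t^n. \tag{3.1.1}$$
We claim that
$$\sum_{H\le\mathfrak S_n\ \rm transitive}M^0(H)=(n-1)!\,\gamma_n. \tag{3.1.2}$$

The function $F^0$ is multiplicative on direct products. Apply 2.9.1 to the Young subgroup defined by a partition $\Pi$ of the set $\{1,\dots,n\}$. We find that $\prod_{B\in\Pi}|B|!\,F^0(\mathfrak S_{|B|})$ is the sum of $M^0(H)$ over the subgroups $H$ whose orbits refine $\Pi$.

In the lattice of set partitions, the Möbius function from a partition with $j$ parts to the top element is $(-1)^{j-1}(j-1)!$. Hence the left-hand member of 3.1.2 is $n!$ times the coefficient of $t^n$ in
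$$\sum_{j\ge1}(-1)^{j-1}(f-1)^j/j=\log f.$$
This proves the claim.

**3.2.** Let $m\ge5$ be a prime. By Galois' theorem, a solvable transitive subgroup of $\mathfrak S_m$ has a unique subgroup of order $m$. The group $\mathfrak S_m$ has $(m-2)!$ subgroups of order $m$, and the normalizer of each is a Frobenius group $L=C_m\rtimes C_{m-1}$.

A subgroup of $L$ not containing $C_m$ lies in one of the $m$ complements, and distinct complements intersect trivially. Thus 2.9.1 gives
$$\sum_{C_m\le H\le L}M^0(H)=m(m-1)F^0(L)-m\big((m-1)F^0(C_{m-1})-1\big)-1. \tag{3.2.1}$$
Therefore the solvable groups contribute $(m-1)!\,s_m$ to 3.1.2 for $n=m$, where
$$s_m=mF^0(L)-mF^0(C_{m-1})+1. \tag{3.2.2}$$

The irreducible characters of $L$ are $m-1$ linear characters and one character of degree $m-1$. Hence we always have $|s_m|\le2m^2$. If $p\nmid m(m-1)$, we get more precisely
$$s_m=m(m-1)\,\eta(m-1)\big(\eta(m)-1\big)+m\,\eta(m)+1. \tag{3.2.3}$$

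**3.3.** Call $m$ *exceptional* if $m\in\{11,23\}$, or if $m=(q^a-1)/(q-1)$ for a prime power $q$ and some $a\ge2$. By Burnside's theorem, a nonsolvable transitive group of prime degree is almost simple, with transitive socle. By the classification of subgroups of prime index in simple groups [4, Theorem 1], such a group is $\mathfrak A_m$ or $\mathfrak S_m$ unless $m$ is exceptional. So, for a nonexceptional prime $m\ge5$,
$$M^0(\mathfrak A_m)+M^0(\mathfrak S_m)=(m-1)!\,(\gamma_m-s_m). \tag{3.3.1}$$

In the expression $m=(q^a-1)/(q-1)$, the case $a=2$ forces $q$ to be a power of $2$, and $a\ge3$ forces $q\le\sqrt m$. Hence there are $O(\sqrt x\log x)$ exceptional primes up to $x$. They have density zero among the primes.

**Lemma 3.4.** *The coefficients of $f$ grow at most polynomially. Setting $t=\exp(2\pi i\tau)$, the function $t^{(p^2-1)/24}f(t)$ is a holomorphic modular form of weight $(p-1)/2$ on a congruence subgroup.*

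**Proof:** The characters of defect zero of $\mathfrak S_n$ correspond to the $p$-cores $\lambda$ of $n$. The residue of such a character is the product $H_\lambda$ of the hook lengths.

We use the abacus, as in [3]. The *beads* of $\lambda$ are the integers $\lambda_j-j$ for $j\ge1$, and the other integers are its *gaps*. The hooks correspond to the pairs formed by a bead and a smaller gap, the hook length being their difference.

The $p$-cores correspond bijectively to the vectors $(x_0,\dots,x_{p-1})\in\mathbb Z^p$ with sum zero. The beads congruent to $i$ modulo $p$ are the integers $pa+i$ with $a<x_i$.

Fix $i>j$ and set $u=x_i-x_j$. We count the hooks joining the classes $i$ and $j$.

- If $u\ge0$, they correspond to the pairs $(a,a')$ with $x_j\le a'\le a<x_i$.
- If $u<0$, they correspond to the pairs $(a,a')$ with $x_i\le a'<a<x_j$.

In both cases there are $u(u+1)/2$ of them, and their lengths are congruent to $\pm(i-j)$ modulo $p$. Since $\eta$ is even, we get
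$$\eta(H_\lambda)=\prod_{i>j}\eta(i-j)^{(x_i-x_j)(x_i-x_j+1)/2}, \tag{3.4.1}$$
which only depends on the vector modulo $2(p-1)$. Counting all the hooks also gives
$$|\lambda|=\frac p2\sum_ix_i^2+\sum_ii\,x_i=\frac1{2p}\sum_i\Big(px_i+i-\frac{p-1}2\Big)^2-\frac{p^2-1}{24}. \tag{3.4.2}$$

Thus our function is a finite linear combination of theta series of rational cosets of a positive definite rational lattice of rank $p-1$. These theta series are modular forms of weight $(p-1)/2$ on congruence subgroups [17, §4.9]. Their coefficients count lattice points, so they grow at most polynomially. ∎

**3.5.** We can now prove Theorem 2.10. By Lemma 3.4, Theorem A2 below applies to $f$, and it leaves two possibilities.

In the first, $|\gamma_m|$ grows exponentially on a set of primes of positive lower density. Since $|s_m|\le2m^2$, we have $\gamma_m\neq s_m$ for all large $m$ in this set.

In the second, $\gamma_m=O(m\log m)$ for prime $m$. Choose a class modulo $p$ on which $\eta$ is neither $0$ nor $1$. By Dirichlet's theorem, the primes $m$ in this class have positive density, and they fulfill $p\nmid m(m-1)$. By 3.2.3, $|s_m|/m^2$ tends to a nonzero limit along them. So again $\gamma_m\ne s_m$ for all large $m$ in this set.

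In both cases, infinitely many of these primes are nonexceptional, and 3.3.1 gives the theorem. ∎

## 4. Proof of the first main result

**4.1.** We first prove that (U) implies (I). Since $p\ge5$, there is a nontrivial even character $\eta$ modulo $p$. We only need (U$_\eta$) for this one character.

Let $b$ be a block of $kG$ and $Q$ any subgroup of ${\rm Aut}(G)_b$. Let $C$ be a cyclic group of order $(p-1)|Q|$. The group $Q\times C$ embeds in all sufficiently large alternating groups. By Theorem 2.10, it therefore embeds in an alternating or symmetric group $W$ such that $O_p(W)=1$ and $M(W)\ne0$.

Any $\alpha\in H^2(Q,\mathbb C^*)$ is the restriction of its inflation $\alpha'$ to $Q\times C$, and the order of $\alpha'$ divides $|Q|$. Hence
$${\rm cor}_Q^{Q\times C}(\alpha)=(\alpha')^{|C|}=1. \tag{4.1.1}$$
By transitivity ${\rm cor}_Q^W$ is trivial, so Corollary 2.8 applies.

**4.2.** The index $n=|W:Q|$ is divisible by $p-1$, so $\nu(y)^n=T^{nd(y)}$ for every $y$. For $d\ge1$, the coefficient of $T^{nd}$ in 2.8.1 vanishes. That is,
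$$|X^d_+(G,b)^Q|=|X^d_-(G,b)^Q|. \tag{4.2.1}$$
This holds for every subgroup $Q$ of ${\rm Aut}(G)_b$. By Burnside's theorem on marks, the two ${\rm Aut}(G)_b$-sets are isomorphic, which proves (I).

**4.3.** Clearly (U) implies (C). For the converse, take from now on $\eta=\omega^2$, where $\omega$ is the Teichmüller character. Then $D(G,e)\in\mathbb Z_p[T]$, and (C) says that $D(G,e)$ is always congruent to a constant modulo $p$. We will remove the modulus by means of wreath products.

**Lemma 4.4.** *Setting $D(T)=D(G,e)$, we have*
$$D(G\wr C_p,e^{\otimes p})=\frac{D(T)^p-D(T^p)}p+pT\big(D(T^p)-D(T)\big). \tag{4.4.1}$$

**Proof:** Use 2.6 with $Q=1$ and $W=C_p$, and apply 2.4.3 with $U=W$.

Given $p$ chains of $G$ of lengths $\ell_1,\dots,\ell_p$, consider the $\mathcal P$-chains whose components reduce to them when repetitions are removed. At each step a nonempty set of components increases. So the signed number of these $\mathcal P$-chains is the coefficient of $\prod_iu_i^{\ell_i}$ in
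$$\sum_{\ell\ge0}(-1)^\ell\Big(\prod_i(1+u_i)-1\Big)^\ell=\prod_i(1+u_i)^{-1}, \tag{4.4.2}$$
namely $\prod_i(-1)^{\ell_i}$. Hence the sum of $\varepsilon(x)\nu(x)$ over $X_{\mathcal P}$ is $D(T)^p$.

By Lemma 2.7 and the equality $\eta^p=\eta$, the same sum over $(X_{\mathcal P})^W$ is $D(T^p)$. Since $F(C_p)=pT$ and $H^2(C_p,\mathbb C^*)=1$, equality 2.4.3 becomes
$$p\,D(G\wr C_p,e^{\otimes p})=D(T)^p-D(T^p)+p^2T\,D(T^p)+E(W). \tag{4.4.3}$$

Here $E(W)/p$ is the contribution to $D(G\wr C_p,e^{\otimes p})$ of the chains not contained in the base group $N$. For such a chain, let $P_i$ be the first term not contained in $N$. If $P_i\cap N\ne1$, insert or delete $P_i\cap N$. By 2.2, these chains cancel.

In the remaining chains, $P_1$ is a complement of $N$. All such complements are conjugate to $W$, whose normalizer is $G\times W$ with $G$ embedded diagonally. Thus the classes of remaining chains are represented by
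$$1<W<P'_1\times W<\dots<P'_\ell\times W, \tag{4.4.4}$$
where $\tau=(1<P'_1<\dots<P'_\ell)$ runs over the chains of $G$ up to conjugacy.

The chain 4.4.4 has stabilizer $G_\tau\times W$ and idempotent $e'_\tau$, where $e'={\rm Br}_W(e^{\otimes p})$ is obtained from $e$ by raising its coefficients to the $p$-th power. Therefore $E(W)/p=-pT\,D(G,e')$.

Finally, an automorphism of $\bar{\mathbb Q}_p$ lifting the Frobenius map of $k$ sends each ${\rm Irr}(G_\tau,e_\tau)$ onto ${\rm Irr}(G_\tau,e'_\tau)$ and preserves degrees. So $D(G,e')=D(T)$, and 4.4.1 follows. ∎

**4.5.** Assume (C), and suppose that some $D(G,e)$ is not constant. Write
$$D(G,e)=D_0+p^ah(T), \tag{4.5.1}$$
where $D_0\in\mathbb Z_p$ and where $h\in T\mathbb Z_p[T]$ is not divisible by $p$. Choose $(G,e)$ with $a$ minimal. By (C) we have $a\ge1$, so $D(G,e)^p\equiv D_0^p\pmod{p^{a+1}}$. Then Lemma 4.4 gives
$$D(G\wr C_p,e^{\otimes p})\equiv\frac{D_0^p-D_0}p-p^{a-1}h(T^p)\pmod{p^a}. \tag{4.5.2}$$
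This contradicts the minimality of $a$. Hence (U$_\eta$) holds for $\eta=\omega^2$.

**4.6.** It remains to reach the other even characters. Let $n\ge1$ be prime to $p$. For the cyclic group $C_n$, definition 2.3.2 gives
$$M(C_n)=\sum_{j\mid n}\mu(n/j)\,j^2\eta(j)=n^2\eta(n)\prod_{\ell\mid n}\big(1-\ell^{-2}\eta(\ell)^{-1}\big)\ne0, \tag{4.6.1}$$
where $\mu$ is the ordinary Möbius function and $\ell$ runs over the prime divisors of $n$.

Apply Corollary 2.8 with $Q=1$ and $W=C_n$. The polynomial 2.8.1 is $D_{\eta^n}(G,e)$ evaluated at $T^n$, so (U$_{\eta^n}$) holds. Every even character modulo $p$ has the form $\omega^{2n}$ with $n\ge1$ prime to $p$. Thus (U) holds, and Theorem 1.6 is proved. ∎

## Appendix: Logarithmic derivatives of modular forms at prime indices

**A1.** Let $f(t)$ be a complex power series with constant term $1$ whose coefficients grow at most polynomially. Assume that, for some integer $a\ge0$, the function $t^af(t)$ with $t=\exp(2\pi i\tau)$ is a holomorphic modular form of integral weight on a subgroup of finite index in ${\rm SL}_2(\mathbb Z)$. Write $tf'/f=\sum_{n\ge1}\gamma_nt^n$.

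Below, $z$ runs over the zeros of $f$ in the open unit disc, always counted with multiplicity. Densities are taken relative to the set of all primes.

**Theorem A2.** *One of the following statements holds.*

(a) *There are $\delta>0$ and $0<\rho<1$ such that $|\gamma_m|\ge\delta\rho^{-m}$ on a set of primes $m$ of positive lower density.*

(b) *We have $\gamma_m=O(m\log m)$ as $m$ runs over the primes.*

The proof needs three lemmas and is completed in A7 and A8.

**Lemma A3.** *There is a constant $\kappa$ such that, for any $y>0$, at most $\kappa/y$ zeros fulfill $|z|\le\exp(-y)$.*

**Proof:** The zeros of a nonzero modular form in the upper half-plane have bounded multiplicities and lie in finitely many ${\rm SL}_2(\mathbb Z)$-orbits. Consider the orbit of $\tau_0$. The image of $\tau_0$ under a matrix with bottom row $(c,d)$ is determined modulo $\mathbb Z$ by $(c,d)$. Its imaginary part is at least $y/2\pi$ if and only if
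$$|c\tau_0+d|^2\le2\pi\,{\rm Im}(\tau_0)/y. \tag{A3.1}$$
The number of nonzero integer pairs fulfilling this inequality is $O(1/y)$. ∎

**Lemma A4.** *For $m\ge2$, choose $R$ such that $\exp(-2/m)\le R\le\exp(-1/m)$ and $f$ has no zero of modulus $R$. Then*
$$\gamma_m=-\sum_{|z|<R}z^{-m}+O(m\log m). \tag{A4.1}$$

**Proof:** The function
$$h(t)=f(t)\prod_{|z|<R}\frac{1-\bar zt/R^2}{1-t/z} \tag{A4.2}$$
is holomorphic and has no zeros on $|t|\le R$. On the circle $|t|=R$, the quotient $|h|/|f|$ is constant. Hence the coefficient of $t^m$ in $\log h$ is
$$b_m=\frac1{\pi R^m}\int_0^{2\pi}\log\big|f(R\exp(i\phi))\big|\,\exp(-im\phi)\,d\phi. \tag{A4.3}$$

By the growth hypothesis, $\log|f|$ is bounded above by $O(\log m)$ on this circle. By Jensen's formula, its mean value is nonnegative. So the mean of its absolute value is $O(\log m)$. Since $R^{-m}\le\exp(2)$, we get $b_m=O(\log m)$.

On the other hand, A4.2 gives
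$$mb_m=\gamma_m+\sum_{|z|<R}z^{-m}-\sum_{|z|<R}(\bar z/R^2)^m. \tag{A4.4}$$
By Lemma A3 the last sum has at most $\kappa m$ terms, and each has modulus at most $\exp(2)$. ∎

**A5.** Call two zeros *equivalent* if their quotient is a root of unity. Each class $Z$ lies on a circle centered at $0$, so it is finite. We denote by $|Z|$ its size, counted with multiplicities, and we say that $Z$ is *null* if $\sum_{z\in Z}z^{-1}=0$.

**Lemma A6.** *If $Z$ is null and $m>|Z|$ is a prime, then $\sum_{z\in Z}z^{-m}=0$.*

**Proof:** Denote by $\boldsymbol\mu_j$ the group of $j$-th roots of unity. Fix $z_0\in Z$. We can choose $j$ prime to $m$ and $s\ge1$ such that every $z\in Z$ fulfills $z_0/z=\xi_z\zeta_z$ with $\xi_z\in\boldsymbol\mu_j$ and $\zeta_z\in\boldsymbol\mu_{m^s}$.

For $\zeta\in\boldsymbol\mu_{m^s}$, let $B_\zeta$ be the sum of the $\xi_z$ with $\zeta_z=\zeta$. Then $\sum_\zeta B_\zeta\zeta=0$.

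The $m^s$-th cyclotomic polynomial remains irreducible over $\mathbb Q(\boldsymbol\mu_j)$. So this relation forces $B_\zeta$ to be constant on the cosets of $\boldsymbol\mu_m$. Since fewer than $m$ of the $B_\zeta$ are nonzero, they all vanish.

Now apply the automorphism $\xi\mapsto\xi^m$ of $\mathbb Q(\boldsymbol\mu_j)$ to each equality $B_\zeta=0$. Multiplying by $\zeta^m$ and summing over $\zeta$ gives the result. ∎

**A7.** Assume first that every class is null, and let $m$ be a prime. By Lemma A6, only the classes with at least $m$ elements contribute to the sum in A4.1.

If such a class lies on the circle of radius $\exp(-y)$, then Lemma A3 gives $m\le\kappa/y$. Its elements therefore fulfill $|z^{-m}|\le\exp(\kappa)$. The sum in A4.1 has at most $\kappa m$ terms, so it is $O(m)$. Thus statement (b) holds.

**A8.** Assume now that some class is not null. Let $\rho$ be the least radius of such a class, and let $Z_1,\dots,Z_s$ be the classes of radius $\rho$ which are not null. Choose $\rho'$ with $\rho<\rho'<1$ such that no zero has modulus in $(\rho,\rho']$. Subtracting from $tf'/f$ its polar parts on $|t|\le\rho'$, we get
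$$\gamma_m=-\sum_{|z|\le\rho}z^{-m}+O\big((\rho')^{-m}\big). \tag{A8.1}$$
For large primes $m$, the null classes contribute nothing to this sum, by Lemma A6.

Choose $z_i\in Z_i$, and set
$$u_i=\rho/z_i,\qquad\beta_i=\sum_{z\in Z_i}z_i/z\ne0. \tag{A8.2}$$
Let $j$ be a common multiple of the orders of all the roots of unity $z_i/z$ occurring here. For primes $m\equiv1\pmod j$ we obtain
$$-\rho^m\gamma_m=S(m)+o(1),\qquad S(m)=\sum_{i=1}^s\beta_iu_i^m. \tag{A8.3}$$

By Vinogradov's theorem [7, Theorem 21.3], the mean value of $u^m$ over the primes $m$ is zero whenever $|u|=1$ and $u$ is not a root of unity. Applying this to the products of $u$ with the $j$-th roots of unity, we see that the same holds over the primes $m\equiv1\pmod j$.

The numbers $u_i$ have modulus $1$, and $u_i/u_{i'}$ is not a root of unity for $i\ne i'$. Hence the mean value of $|S(m)|^2$ over these primes is $\sum_i|\beta_i|^2>0$. Since $S$ is bounded, $|S(m)|$ stays above a positive constant on a set of primes of positive lower density. By A8.3, statement (a) holds. This completes the proof of Theorem A2. ∎
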